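\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\poly}{{\rm poly}}
\newcommand{\head}{{\rm head}}
\newcommand{\est}{{\rm est}}
\def\tO{\tilde{O}}
\def\eps{\epsilon}

\begin{document}

\title{Fully Dynamic Approximate Shortest Paths in Weighted Graphs via Low-Recourse Hopsets and Rectangular Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an undirected $n$-vertex graph with weights in $[1,W]$ that undergoes edge insertions and deletions. When $G$ is unweighted, its $(1+\eps)$-approximate distances are known to be maintainable as fast as reachability in a directed graph. For weighted graphs a polynomial gap has remained. We close this gap.

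For every constant $\eps>0$ we give deterministic algorithms with worst-case update time $O(n^{1.407}\log (nW))$ for a single pair, and $O(n^{1.529}\log (nW))$ for all distances from a single source. The previous exponents were $1.816$ and $1.823$, and required randomization. With the matrix multiplication bounds announced in 2026, our exponents become $1.31$ and $1.501$. We also obtain a dynamic distance oracle with sublinear query time that improves on previous work even in unweighted graphs.

These bounds come from a black-box reduction. It shows that the weighted problem, the unweighted problem, and reachability in digraphs with few layers have the same exponents. Its main ingredient is a $(1+\eps)$-hopset with hopbound $n^{o(1)}$, of which only $n^{o(1)}\log(nW)$ edges change in any single update.
\end{abstract}

\section{Introduction}

This paper is about maintaining {\em $(1+\eps)$-approximate shortest paths} (henceforth, $(1+\eps)$-ASP) in an undirected graph $G=(V,E,w)$ with $n$ vertices and weights in $[1,W]$. The graph is {\em fully dynamic}: each update inserts, deletes or reweights one edge. After every update we need estimates that lie between $d_G(u,v)$ and $(1+\eps)d_G(u,v)$. All time bounds are worst-case. In the introduction $\eps$ is a constant and $W$ is polynomial in $n$. Unless we say otherwise, numerical exponents use the matrix multiplication bounds of \cite{GU18}, so that they can be compared with earlier work.

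On a dense graph, running Dijkstra's algorithm after each update takes $\Theta(n^2)$ time. For small $\eps$, fast matrix multiplication is believed to be necessary for doing polynomially better \cite{AV14}. The natural benchmark is directed reachability, which is solved by maintaining the inverse of a matrix. This takes $O(n^{1.407})$ time per update for a single pair \cite{BNS19}, and $O(n^{1.529})$ for a single source \cite{S04}. Sankowski \cite{S08} asked whether the gap between reachability and distances can be closed (see the discussion in \cite{BFN22}). We answer this question affirmatively for $(1+\eps)$-ASP in weighted undirected graphs. Our results do not cover directed graphs or exact distances.

Below we compare our bounds with the known ones, for each type of output in turn.

\subsection{Single Pair and Single Source}

The first subquadratic bound for weighted graphs is due to van den Brand and Nanongkai \cite{BN19}. Their randomized algorithm maintains single-source $(1+\eps)$-ASP in $\tO(n^{1.823})$ time per update, also in directed graphs. It would take $\tO(n^{1.75})$ time even if the matrix multiplication exponent $\omega$ were 2. For a single pair, Alokhina and van den Brand \cite{AB24} obtain $\tO(n^{1.816})$ update time and also report a path. To our knowledge, no better bounds were known for weighted undirected graphs.

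Much more is known in the unweighted undirected case. Bergamaschi et al.\ \cite{BHG21} gave a randomized algorithm with update time $O(n^{1.529})$. Then van den Brand, Forster and Nazari \cite{BFN22} matched both reachability bounds deterministically. (For recent work on exact distances in unweighted graphs, see \cite{BKP26}.)

We match both bounds deterministically in weighted graphs; see Table~\ref{table:main}. More generally, for a fixed set $S$ of sources we maintain all distances in $S\times V$ in time $O(n^{1.529})+|S|\cdot n^{1+o(1)}$ per update. Our algorithms use dynamic matrix inverse as a black box. Hence the recent preprints \cite{O26,U26} on matrix multiplication lower our exponents $1.407$ and $1.529$ to $1.31$ and $1.501$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Output & Our time (weighted) & Previous, weighted & Previous, unweighted\\
\hline
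One distance & $n^{1.407}$ & $n^{1.816}$ $\dagger$ \cite{AB24} & $n^{1.407}$ \cite{BFN22}\\
\hline
Distances from a source & $n^{1.529}$ & $n^{1.823}$ $\dagger$ \cite{BN19} & $n^{1.529}$ \cite{BFN22}\\
\hline
One path & $n^{1.529}$ & $n^{1.816}$ $\dagger$ \cite{AB24} & $n^{1.529}$ \cite{AB24}\\
\hline
Oracle (update, query) & $n^{1.58},\ n^{0.45}$ & $n^{1.863},\ n^{0.666}$ $\dagger$ \cite{BN19} & $n^{1.788},\ n^{0.45}$ $\dagger$ \cite{BFN22}\\
\hline
\end{tabular}
\caption{Worst-case times for fully dynamic $(1+\eps)$-ASP in undirected graphs, up to $n^{o(1)}$ factors. Randomized algorithms are marked by $\dagger$.}\label{table:main}
\end{table}

\subsection{Distance Oracles}

A dynamic distance oracle answers queries about arbitrary pairs. The first one with stretch $1+\eps$, subquadratic update time and sublinear query time appeared in \cite{BN19}. On weighted graphs its update time is $\tO(n^{1.863})$ and its query time is $\tO(n^{0.666})$. For unweighted graphs, \cite{BFN22} achieved $n^{1.788+o(1)}$ and $O(n^{0.45})$. Both oracles are randomized.

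Our oracle is deterministic, and has the same tradeoff as dynamic matrix inverse. For instance, it achieves update time $O(n^{1.529})$ with query time $O(n^{0.529})$, or update time $O(n^{1.58})$ with query time $O(n^{0.45})$.

\subsection{Additional Results}

The {\em recourse} of a dynamic graph structure is the number of its edges that change in one update. We maintain a $(1+\eps)$-hopset with $n^{1+o(1)}$ edges, hopbound $n^{o(1)}$, and worst-case recourse $n^{o(1)}$. The earlier dynamic $(1+\eps)$-hopsets that we know of either handle only deletions \cite{HKN14,LN22}, or are rebuilt after each update \cite{B09}.

We also show that our reduction has a converse (Corollary~\ref{cor:equiv}). So a polynomial improvement of our oracles would improve dynamic reachability in digraphs with few layers. In the other direction, any improved oracle for unweighted graphs, with polynomial dependence on $1/\eps$, carries over to weighted graphs.

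\subsection{Technical Overview}\label{sec:tech}

Write $d_J^{(h)}(u,v)$ for the least length of a $u$--$v$ path with at most $h$ edges in a graph $J$. A set $H$ of weighted edges on $V$ is a {\em $(1+\eps,\beta)$-hopset} of $G$ \cite{C00} if all $u,v\in V$ satisfy
\[
d_G(u,v)\le d^{(\beta)}_{G\cup H}(u,v)\le(1+\eps)d_G(u,v)~.
\]
Our starting point is an idea of Elkin and Neiman \cite{EN20} for static multi-source ASP. Algebraic algorithms pay for every hop of a path, so one first adds a hopset, and then lets rectangular matrix multiplication handle the few hops that remain. Dynamic matrix inverse also rests on rectangular products, and it maintains approximate $h$-hop distances with overhead $\poly(h)$. We would therefore like to run it on $G\cup H$.

The algorithm of \cite{BFN22} avoids hopsets. It treats short distances algebraically, and long ones by an emulator with a small additive error. With weights, that error scales with the heaviest edge on the path. A path with a few heavy edges and many light ones then escapes both methods.

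Two obstacles arise when the plan of \cite{EN20} is made dynamic. First, every change in $H$ costs one algebraic update, while a single update of $G$ may change almost all distances. We use a hierarchy of sets $A_0=V,A_1,\dots,A_\kappa$ in the style of Thorup and Zwick \cite{TZ05}. A vertex $u\in A_i$ needs accurate edges, which we call {\em shortcuts}, only to vertices of $A_i$ that are much closer to it than $A_{i+1}$ is. These edges depend only on a small ball around $u$, and each vertex lies in few such balls. When an update hits the ball of $u$, we drop the shortcuts of $u$ and promote it to $A_{i+1}$. The vertex $u$ also needs a route to $A_{i+1}$, and one deletion may break many of these routes. However, they may be inaccurate by a factor of $n^{o(1)}$. We put the endpoints of updated edges into $A_{i+1}$, so that a broken route still ends in $A_{i+1}$, and we encode the routes by shallow trees of {\em links} that are cheap to split.

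Second, the weight of a new shortcut is a $(1+\eps)$-approximate distance, which is what we are trying to compute. In our construction the {\em choice} of shortcuts depends only on a crude spanner. Their weights can then be found scale by scale, using the algebraic structure built on the lower scales. As the weights do not affect the choice, the recourse does not multiply from one scale to the next.

Several ingredients are borrowed. The stretch analysis follows \cite{EN19,HP19}, and building a hopset from its lower scales goes back to \cite{C00}. Endpoints of updates are passed to a higher level in dynamic oracles with large stretch \cite{FGNS23,KMG24,HLS24}, and overloaded vertices are set aside in \cite{GW20}. Our links are a variant of Euler tour trees \cite{HK99}. For the worst-case bound we use a balancing argument of Dietz and Sleator \cite{DS87}.

\subsection{Organization}

Section~\ref{sec:prel} collects the known tools. In Section~\ref{sec:hopset} we choose the edges of the hopset and bound their recourse. In Section~\ref{sec:ASP} we compute their weights and derive the algorithms for $(1+\eps)$-ASP.

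\section{Preliminaries}\label{sec:prel}

Let $G_t$ be the graph after $t$ updates, and let $d_t$ be its metric. We write $d$ when the time is clear. {\em Step $t$} is the processing of the $t$-th update. An update of the edge $\{x,y\}$ {\em touches} $x$ and $y$. Arithmetic on weights takes constant time, $\log$ is base 2, and $n$ is larger than a suitable constant.

Fix $1/n\le\eps<1$ and an integer $2\le\kappa\le\log n$. Set
\[
\Gamma=n^{1/\kappa}\cdot\left(\frac{\log^\kappa n}{\eps}\right)^{\kappa},
\]
and write $O^*(f)$ for $f\cdot\Gamma^{O(1)}$, where the exponent does not depend on $n,\eps,\kappa$. For any constant $\delta>0$, a large constant $\kappa$ gives $O^*(1)\le n^\delta\poly(1/\eps)$. If $\eps\ge n^{-o(1)}$, a slowly growing $\kappa$ gives $O^*(1)=n^{o(1)}$.

\paragraph{Reducing the Weights.}
We use standard rounding \cite{KS97,Z02}. For each power of two $1\le D\le 2nW$, let $\xi=\eps D/(2n)$. Keep a copy of $G$ without the edges heavier than $D$, in which every other weight $w$ is replaced by $\lceil w/\xi\rceil$. Multiplied by $\xi$, a distance in this copy is at least $d(u,v)$. It is at most $d(u,v)+n\xi\le(1+\eps)d(u,v)$ when $D/2\le d(u,v)\le D$. So it suffices to take the best answer over all copies, or the union of their rescaled hopsets. At the cost of a factor $O(\log(nW))$ and of a constant factor in $\eps$, we assume from now on that the weights are integers in $[1,n^3]$. Every simple path then has length less than $n^4$.

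\paragraph{Splitting a Path.}
For an integer $q\ge1$, a path of length $D>0$ can be {\em $q$-split}: it consists of at most $q$ segments of length at most $D/q$, with a single edge between consecutive segments. (A segment may be a single vertex.) To see this, take each segment to be as long as possible. A segment together with the edge after it is longer than $D/q$, so there are fewer than $q$ such edges.

\paragraph{Spanners and Bunches.}
A {\em $\lambda$-spanner} is a subgraph that preserves all distances up to a factor of $\lambda$. For any integer $j\ge 1$, the deterministic algorithm of Roditty, Thorup and Zwick \cite{RTZ05} finds a $(2j-1)$-spanner with $O(jn^{1+1/j})$ edges of a weighted $m$-edge graph in $O(j(m+n))$ time. We make it dynamic by sparsification \cite{EGIN97}. Let $\lambda=(2\lceil\log n\rceil)^\kappa$.

\begin{lemma}\label{lem:spanner}
A $\lambda$-spanner $G'_t$ of $G_t$ with $\tO(n)$ edges can be maintained deterministically in $O^*(n)$ time per step, after $\tO(n^2)$ preprocessing.
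\end{lemma}
\begin{proof}
Take a tree of depth $\kappa$ and arity at most $\lceil n^{1/\kappa}\rceil$ whose leaves are the vertices. Leaf $v$ holds the edges whose smaller endpoint is $v$. Each inner node holds a spanner, with $j=\lceil\log n\rceil$, of the union of its children's graphs. The root holds $G'_t$. An update recomputes $\kappa$ spanners, each of a graph with $\tO(n^{1+1/\kappa})$ edges.
\end{proof}

The next lemma is also standard (cf.\ \cite{TZ05,RTZ05}). Throughout, $K=\lceil10n^{1/\kappa}\ln n\rceil$.

\begin{lemma}\label{lem:bunch}
Let $d'$ be the metric of a graph on $V$ with $\tO(n)$ edges, and let $A\subseteq V$. In $\tO(nK)$ time one can find $Z\subseteq A$ with $|Z|\le1+|A|\ln n/K$, such that for every $v\in V$ the {\em bunch}
\[
B(v)=\{u\in A~:~d'(u,v)<d'(v,Z)\}
\]
has fewer than $K$ vertices. The bunches, and the distances to their members, are found in the same time.
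\end{lemma}
\begin{proof}
Run Dijkstra's algorithm from all of $A$ at once, letting each vertex accept labels from up to $K$ distinct sources, with ties broken by source. This lists the $K$ members of $A$ nearest to each vertex, or all reachable members if there are fewer. Choose $Z$ greedily to hit all the lists of size $K$. Each choice hits at least a $K/|A|$ fraction of the remaining lists, which gives the bound on $|Z|$. The bunch $B(v)$ is contained in the list of $v$ and is disjoint from $Z$, so $|B(v)|<K$.
\end{proof}

\paragraph{Matrix Inverse and Layered Reachability.}
Let $\omega(x,y,z)$ be the exponent of multiplying an $n^x\times n^y$ matrix by an $n^y\times n^z$ matrix in characteristic zero, and let $\omega=\omega(1,1,1)$. As usual, these exponents absorb an arbitrarily small constant. Each is then attained by a fixed bilinear algorithm over $\mathbb{Q}$, which works modulo all but finitely many primes. We use only such primes.

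\begin{theorem}[\cite{S04,BNS19}]\label{thm:inverse}
Consider an $N\times N$ matrix over a field that undergoes entry updates and stays non-singular. Let $0\le\nu\le\mu\le1$. There are deterministic data structures that use $O(N^\omega)$ field operations for preprocessing, $O(N^a)$ in the worst case for an update, and $O(N^b)$ to return an entry of the inverse, for each of
\begin{align}
a&=\max\{\omega(1,1,\mu)-\mu,\ 1+\mu\}, & b&=\mu~;\label{eq:sank}\\
a&=\max\{\omega(1,1,\mu)-\mu,\ \omega(1,\mu,\nu)-\nu,\ \mu+\nu\}, & b&=a~.\label{eq:bns}
\end{align}
\end{theorem}

In the {\em layered reachability} problem, the $N$ vertices of a digraph are partitioned into layers $0,\dots,h$, and each arc leads from a layer to the next one. Arcs are inserted and deleted. A query asks whether a given vertex of the first layer reaches a given vertex of the last layer. A {\em $(p,a,b)$-structure} is a deterministic data structure for this problem whose preprocessing, update and query times are $N^p$, $N^a$ and $N^b$, up to $\poly(h,\log N)$ factors.

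Theorem~\ref{thm:inverse} yields $(\omega,a,b)$-structures by path counting \cite{KS02,S04}. If $C$ is the adjacency matrix, then $I-C$ is invertible modulo every prime, and $(I-C)^{-1}=\sum_iC^i$ counts paths. A nonzero count is at most $N^h$, so it has at most $h\log N$ prime divisors. It thus suffices to maintain the inverse modulo $\lfloor h\log N\rfloor+1$ primes of $O(\log N)$ bits.

\section{A Hopset with Low Recourse}\label{sec:hopset}

In this section we choose the edges of the hopset. They are of two kinds, and parallel edges are allowed. Each edge must meet the following requirement for as long as it is present.
\begin{itemize}
\item A {\em link} $\{u,v\}$ has a fixed weight in $[1,4n^4]$. The current graph contains a $u$--$v$ path of at most this length, which can be listed in $O(n)$ time.
\item A {\em shortcut} $e=\{u,v\}$ joins two distinct connected vertices. Neither $d(u,v)$ nor the set of $u$--$v$ paths of length at most $2d(u,v)$, with their edge weights, changes. The shortcut has no weight yet, but it has a fixed estimate $\est(e)<n^4$ with $d(u,v)\le\est(e)\le\lambda d(u,v)$.
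\end{itemize}
Set $\ell=\lceil\log n\rceil+1$ and $\Lambda=16\ell\lambda^2$. One level of the hierarchy is given by the following lemma, which we prove in the next two subsections.

\begin{lemma}\label{lem:level}
Let $N\le n$, and let $R\ge3K$ be an integer. Suppose that a set $A\subseteq V$ changes over time, that $|A|\le N$ always holds, and that at most $R$ vertices enter $A$ in each step. Given the spanner of Lemma~\ref{lem:spanner}, one can maintain a set $A^+\subseteq V$ and $O(nK)$ links and shortcuts with the properties below. The preprocessing and each step take $\tO(nK)$ time.
\begin{enumerate}
\item[(a)] $|A^+|\le N/n^{1/\kappa}+9R$, and at most $5R$ vertices enter $A^+$ in each step.
\item[(b)] In each step, $O(RK^2\log n)$ links and shortcuts are inserted or deleted.
\item[(c)] Let $u,v\in A$ be distinct and connected. Then either $\{u,v\}$ is a shortcut, or a (possibly empty) path of at most $\ell$ links and of length at most $\Lambda\cdot d(u,v)$ leads from $u$ to $A^+$.
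\end{enumerate}
\end{lemma}

\subsection{A Single Snapshot}

A {\em snapshot} taken at time $t_0$ stores the set $A^\circ=A$ and the spanner at that time. Let $d'$ be the metric of this stored spanner. Apply Lemma~\ref{lem:bunch} to $A^\circ$ and $d'$, and let $r(v)=d'(v,Z)\in[0,\infty]$. For $u\in A^\circ$ and $v\in V$ we have
\begin{equation}\label{eq:half}
d'(u,v)<r(u)/2\quad\Longrightarrow\quad u\in B(v)~,
\end{equation}
because then $r(v)\ge r(u)-d'(u,v)>d'(u,v)$. Say that $u\in A^\circ$ {\em covers} $v\ne u$ if $d'(u,v)<r(u)/(4\lambda)$. By \eqref{eq:half}, every vertex is covered by fewer than $K$ vertices.

None of the above changes after time $t_0$. What changes are three growing sets, all initially empty: the touched vertices $T$, the newcomers $Y$, and the promoted vertices $X$. They are updated in each later step by Algorithm~\ref{alg:snap}. Note that $A\subseteq A^\circ\cup Y$ after every step.

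\begin{algorithm}[ht]
\caption{$\texttt{SnapshotStep}(x,y)$, for an update of the edge $\{x,y\}$}\label{alg:snap}
\begin{algorithmic}[1]
\STATE Add $x,y$ to $T$, and add $B(x)\cup B(y)$ to $X$;
\STATE Add $A\setminus A^\circ$ to $Y$;
\STATE If $A^\circ\setminus X\neq\emptyset$, add to $X$ a vertex of $A^\circ\setminus X$ that covers the most vertices of $Y$;
\end{algorithmic}
\end{algorithm}

The {\em output set} of the snapshot is $Z\cup T\cup X\cup Y$. In one step $X$ gains fewer than $2K$ vertices and $Y$ gains at most $R$. So the output set gains at most $2+2K+R\le2R$ vertices.

\paragraph{Shortcuts.}
Each $u\in A^\circ\setminus X$ {\em owns} a shortcut to every $v\in A^\circ\cup Y$ that it covers. Its estimate is $d'(u,v)$.

\begin{claim}\label{claim:ball}
If $u\in A^\circ\setminus X$ at time $t$, then $G_{t_0}$ and $G_t$ have the same paths that start at $u$ and are shorter than $r(u)/(2\lambda)$, with the same edge weights.
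\end{claim}
\begin{proof}
Let $x\in T$. Then $u\notin B(x)$, so \eqref{eq:half} gives $d'(u,x)\ge r(u)/2$, and hence $d_{t_0}(u,x)\ge r(u)/(2\lambda)$. An edge with an endpoint outside $T$ is the same in both graphs. Take a path as in the claim, in either graph. If it met $T$, its prefix up to the first vertex of $T$ would be a path of $G_{t_0}$, contradicting the last inequality. So it avoids $T$, and lies in both graphs.
\end{proof}

A shortcut $\{u,v\}$ owned by $u$ has $2d_{t_0}(u,v)\le2d'(u,v)<r(u)/(2\lambda)$. By Claim~\ref{claim:ball}, it meets the requirement on shortcuts. The purpose of line 3 is to prevent any vertex from owning many shortcuts, since all of them disappear when it is promoted.

\begin{claim}\label{claim:load}
In each of the first $3n$ steps after $t_0$, at most $O(RK^2\log n)$ shortcuts appear or disappear.
\end{claim}
\begin{proof}
New shortcuts end at new members of $Y$, so at most $RK$ appear in a step. Let the {\em load} of a vertex be the number of shortcuts to $Y$ that it owns, and pad the list of loads with infinitely many zeros. Let $m_i(t)$ be the average of the $i$ largest loads after step $t$. Lines 1 and 2 raise loads by at most $RK$ in total, and line 3 resets a largest load to zero. The $i$ largest loads after line 3 are those ranked $2,\dots,i+1$ before it. Therefore, as in \cite{DS87},
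\[
m_i(t)\le m_{i+1}(t-1)+\frac{RK}{i+1}~.
\]
All loads are zero at time $t_0$, so $m_1(t_0+j)\le RK\ln(j+1)$. In addition, $u$ owns fewer than $K$ shortcuts to $A^\circ$, since they end in $B(u)$. Thus each vertex owns $O(RK\log n)$ shortcuts. They disappear only when their owner is promoted, and fewer than $2K$ vertices are promoted in a step.
\end{proof}

\paragraph{Links.}
Let $F$ be a shortest path forest of the stored spanner, rooted at $Z$. It spans the vertices with $r(v)<\infty$. Number them $0,1,2,\dots$ in preorder, so that every subtree is an interval. Let $\head(u)$ be the nearest ancestor of $u$ that lies in $Z\cup T$, possibly $u$ itself. Each edge on the path of $F$ from $u$ to $\head(u)$ has an untouched lower endpoint. So this path is present in the current graph, and its length is at most $r(u)$.

Give every $u\in A^\circ$ with $0<r(u)<\infty$ the {\em color} $(\head(u),\lceil\log r(u)\rceil)$. A {\em dyadic interval} is an interval $[i2^g,(i+1)2^g)$ contained in $[0,2^{\ell-1})$. For each color $(z,j)$ we create the following links, all of weight $2^{j+1}$. Here ``first'' refers to the preorder.
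\begin{itemize}
\item A link from the first vertex of this color to $z$, unless they coincide.
\item For each dyadic interval in which both halves contain this color, a link between the first vertices of this color in the two halves.
\end{itemize}
There are at most $|A^\circ|$ links. Both ends of a link reach $z$ by intact paths of $F$ of length at most $2^j$. Hence the path of $F$ between them meets the requirement on links.

\begin{claim}\label{claim:links}
Every colored vertex $u$ reaches $\head(u)$ by at most $\ell$ links, of total length at most $4\ell r(u)$. In each step, $O(\log^2n)$ links appear or disappear.
\end{claim}
\begin{proof}
Go through the dyadic intervals containing $u$, from the smallest to the largest, and follow the first vertex of $u$'s color in them. Each time it changes, it moves along a link. At most one more link leads to $\head(u)$. All these links weigh less than $4r(u)$.

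Now suppose that a vertex $x$ of $F$, not yet in $Z\cup T$, joins $T$. Let $z$ be its former head, and let $P$ be the interval of its subtree. The only effect is that the vertices of $P$ with head $z$ now have head $x$. If a dyadic interval is contained in $P$ or disjoint from it, then its partition into colors stays the same, and so do its links. There are at most $2\ell$ other dyadic intervals, and only the $O(\log n)$ colors $(z,j)$ and $(x,j)$ are affected. Finally, a step adds at most two vertices to $T$.
\end{proof}

\begin{claim}\label{claim:c}
Property (c) holds for the links, the shortcuts and the output set of a snapshot.
\end{claim}
\begin{proof}
If $u\in Z\cup X\cup Y$, take the empty path. Otherwise $u\in A^\circ\setminus X$ and $r(u)>0$. Suppose that $d_t(u,v)<r(u)/(4\lambda^2)$. By Claim~\ref{claim:ball} we have $d_{t_0}(u,v)\le d_t(u,v)$, so $d'(u,v)<r(u)/(4\lambda)$. As $v\in A^\circ\cup Y$, the vertex $u$ owns a shortcut to $v$. In the remaining case $r(u)\le4\lambda^2d_t(u,v)<\infty$. Then Claim~\ref{claim:links} gives a path to $\head(u)\in Z\cup T$ of length at most $\Lambda d_t(u,v)$.
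\end{proof}

\subsection{Replacing Snapshots}

The output set of a snapshot keeps growing, so snapshots must be replaced. We spread each replacement over many steps.

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Let $\zeta=1+N\ln n/K$ and $\tau=\lceil\zeta/R\rceil\le n$. We take a snapshot at every time divisible by $\tau$, and keep it for three phases of $\tau$ steps each. At any time, at most one snapshot is in each phase. A snapshot {\em publishes} some of its links, shortcuts and output vertices. The set $A^+$ and the edges of the lemma are those currently published. An edge that disappears from its snapshot is withdrawn at once, and apart from that the rules are as follows.
\begin{itemize}
\item In the first phase, the initial edges and the set $Z$ are each published in $\tau$ nearly equal portions, skipping edges that have already disappeared. Items that appear later are published at once.
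\item In the second phase, all items of the snapshot are published.
\item When the third phase begins, the output set is withdrawn. Nothing more is published, and the edges are withdrawn in $\tau$ nearly equal portions.
\end{itemize}
The snapshot of time 0 is published in full during preprocessing. So some snapshot is always published in full, and Claim~\ref{claim:c} gives (c).

At most two snapshots contribute to $A^+$. A portion of $Z$ has at most $\lceil\zeta/\tau\rceil\le R$ vertices, so at most $R+2\cdot2R$ vertices enter $A^+$ in a step. Since $\tau R\le\zeta+R$,
\[
|A^+|\le2(\zeta+2\tau\cdot2R)\le10\zeta+8R\le N/n^{1/\kappa}+9R~.
\]
This proves (a).

A snapshot has at most $(K+1)|A^\circ\cup Y|$ edges. This is $O(nK)$. It is also $O(\tau RK^2)$, because $N\le\zeta K\le\tau RK$ and $|Y|\le3\tau R$. Hence a portion has $O(RK^2)$ edges, and (b) follows from Claims~\ref{claim:load} and~\ref{claim:links}.

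Taking a snapshot costs $\tO(nK)$ time. Within the same time we can, in every step, execute Algorithm~\ref{alg:snap}, list all edges of a snapshot from its bunches and its forest, and compare them with the previous list.
\end{proof}

\subsection{The Hierarchy and its Stretch}\label{sec:hier}

Let $R_i=3K\cdot5^i$ and $N_i=\min\{n,\ n^{1-i/\kappa}+3R_i\}$. Set $A_0=V$. For $i=0,\dots,\kappa-1$, {\em level $i$} applies Lemma~\ref{lem:level} to $A_i$ with parameters $N_i,R_i$, and defines $A_{i+1}=A_i^+$. By (a), at most $R_{i+1}$ vertices enter $A_{i+1}$ in a step, and $|A_{i+1}|\le n^{1-(i+1)/\kappa}+12R_i$. So $|A_{i+1}|\le N_{i+1}$, as the next level requires. (The sets need not be nested.)

In particular, $|A_\kappa|\le1+3R_\kappa=O^*(1)$. In every step, level $\kappa$ discards its shortcuts and creates a new one for every two connected vertices of $A_\kappa$. The estimate is their distance in the current spanner, found by Dijkstra's algorithm. This level satisfies (c) with $A_{\kappa+1}=\emptyset$.

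Altogether there are $O^*(n)$ links and shortcuts. A step takes $O^*(n)$ time and changes $O^*(1)$ of them. For the analysis, let $\hat H$ consist of all the links and shortcuts, where a shortcut $\{u,v\}$ gets the exact weight $d(u,v)$. No path of $G\cup\hat H$ is shorter than the distance in $G$ between its ends.

\begin{lemma}\label{lem:stretch}
Let $0<\eta\le1$, $c=2\Lambda+3$ and $q=\lceil4c(\kappa+1)/\eta\rceil$. At all times, $\hat H$ is a $(1+\eta,\beta)$-hopset of $G$ with $\beta=(3q)^{\kappa+1}$.
\end{lemma}
\begin{proof}
Let $\eta'=\eta/(\kappa+1)$. We show by induction on $i=0,\dots,\kappa+1$ that for all connected $x,y$, the graph $G\cup\hat H$ has a path with at most $(3q)^i$ edges that either
\begin{enumerate}
\item[(i)] joins $x$ and $y$, and has length at most $(1+i\eta')d(x,y)$, or
\item[(ii)] leads from $x$ to $A_i$, and has length at most $c\cdot d(x,y)$.
\end{enumerate}
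This proves the lemma, since $A_{\kappa+1}=\emptyset$. For $i=0$ the empty path satisfies (ii).

Assume the statement for some $i\le\kappa$, and let $D=d(x,y)$. We may assume $D>0$. Take a $q$-split of a shortest $x$--$y$ path. Call a segment {\em good} if its ends satisfy (i). If all segments are good, replacing each by its path gives (i) for $i+1$.

Otherwise, let $x'$ be the start of the first segment that is not good, and let $y'$ be the end of the last such segment. Replace the good segments before $x'$ and after $y'$ by their paths. Condition (i) is symmetric, so (ii) holds from both ends of a segment that is not good. Hence there are paths from $x'$ to some $u\in A_i$, and from $y'$ to some $v\in A_i$, each of length at most $cD/q$. It follows that
\[
d(u,v)\le d(x',y')+2cD/q\le2D~.
\]
If $u=v$, or if $\{u,v\}$ is a shortcut, then the route $x,x',u,v,y',y$ has length at most
\[
(1+i\eta')\bigl(D-d(x',y')\bigr)+d(x',y')+4cD/q\le(1+(i+1)\eta')D~,
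\]
which gives (i). Otherwise, property (c) extends the route $x,x',u$ to $A_{i+1}$. The total length is at most $2D+D+2\Lambda D=cD$, which gives (ii).

In all cases the number of edges is at most $(q+2)(3q)^i+q+\ell$. This is at most $(3q)^{i+1}$, because $q\ge\ell+2$.
\end{proof}

\section{Fully Dynamic ASP in Weighted Graphs}\label{sec:ASP}

Fix a $(p,a,b)$-structure for layered reachability. Let $L=\lceil4\log n\rceil+1$ and $\eta=\eps/(4L+4)$, so that $(1+\eta)^{2L+2}\le e^{\eps/2}\le1+\eps$. Take $\beta$ from Lemma~\ref{lem:stretch}, and set $h=4\lambda(\beta+1)$. Both $\beta$ and $h$ are $(\log^\kappa n/\eps)^{O(\kappa)}=O^*(1)$.

\subsection{Distances with Few Hops}

By rounding once more, the structure can approximate $h$-hop distances.

\begin{lemma}\label{lem:oracle}
Let $J$ be a fully dynamic multigraph on $V$, with weights in $[1,4n^4]$ and degrees $O^*(n)$. There is a deterministic oracle with preprocessing time $O^*(n^p+n^2)$, update time $O^*(n^a)$ and query time $O^*(n^b)$, which given $u,v$ returns a value $\Delta$ with
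\[
d_J(u,v)\le\Delta\le(1+\eta)\,d_J^{(h)}(u,v)~.
\]
If $\Delta<\infty$, then a $u$--$v$ path of $J$ with $O^*(1)$ edges and length at most $\Delta$ can be found in $O^*(n^{1+b})$ time.
\end{lemma}
\begin{proof}
Let $M=\lceil2h/\eta\rceil+h$. For each power of two $1\le D\le8n^5$, let $\xi=\eta D/(2h)$, and let $J_D$ be $J$ with the weights $\hat w=\lceil w/\xi\rceil\ge1$. Build a digraph with $M+1$ layers, each a copy of $V\times\{0,\dots,M\}$. Between consecutive layers put all arcs $(x,i)\to(x,i)$. For every edge $e=\{x,y\}$, in both directions, also put the arcs $(x,i)\to(y,i+\hat w(e))$ with $i+\hat w(e)\le M$. Parallel arcs are handled by counters. This digraph has $O^*(n)$ vertices, and an update of $J$ changes $O^*(1)$ arcs.

The vertex $(u,0)$ of the first layer reaches $(v,i)$ in the last layer exactly when $J_D$ has a $u$--$v$ walk of length $i$. So $M+1$ reachability queries determine $d_{J_D}(u,v)$ if it is at most $M$. Return the least value $\xi\cdot d_{J_D}(u,v)$ found over all $D$, or $\infty$ if there is none. This is at least $d_J(u,v)$. When $D/2\le d_J^{(h)}(u,v)\le D$, we have $d_{J_D}(u,v)\le d_J^{(h)}(u,v)/\xi+h\le M$. The upper bound follows, since $h\xi\le\eta\, d_J^{(h)}(u,v)$.

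To find a path, take the best $D$ and determine all distances from $u$ in $J_D$ that are at most $M$. Then walk back from $v$ along a shortest path of $J_D$. This scans the edges of at most $M$ vertices.
\end{proof}

\subsection{Weighing the Shortcuts}

The {\em scale} of a shortcut $e$ is $\lceil\log\est(e)\rceil\in\{0,\dots,L-1\}$. For $\sigma=0,\dots,L$, let $J^\sigma$ consist of $G$, all the links, and the shortcuts of scale less than $\sigma$. We keep an oracle ${\cal O}_\sigma$ of Lemma~\ref{lem:oracle} for each $J^\sigma$. A shortcut gets its weight when it is inserted, and keeps it until it is deleted. Updates are handled by Algorithm~\ref{alg:update}, and distance queries are answered by ${\cal O}_L$.

\begin{algorithm}[ht]
\caption{$\texttt{Update}(x,y)$}\label{alg:update}
\begin{algorithmic}[1]
\STATE Update the spanner, and then the levels $0,1,\dots,\kappa$ in this order;
\STATE In every oracle, update the edge $\{x,y\}$ and the links, and remove the deleted shortcuts;
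\FOR{$\sigma=0,\dots,L-1$}
\FOR{each new shortcut $\{u,v\}$ of scale $\sigma$}
\STATE Set its weight to the answer of ${\cal O}_\sigma$ on $u,v$;
\STATE Insert it into ${\cal O}_{\sigma+1},\dots,{\cal O}_L$;
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

The preprocessing follows the same order. For $\sigma=0,\dots,L$, it builds ${\cal O}_\sigma$ and uses it to weigh the shortcuts of scale $\sigma$. Call a shortcut $\{u,v\}$ of scale $\sigma$ {\em accurate} if its weight lies between $d(u,v)$ and $(1+\eta)^{2\sigma+2}d(u,v)$.

\begin{claim}\label{claim:scale}
Suppose that all shortcuts of scale less than $\sigma$ are accurate and have been inserted into ${\cal O}_\sigma$. Then the answer of ${\cal O}_\sigma$ on $u,v$ is at least $d(u,v)$. If $d(u,v)\le2^\sigma$, then it is at most $(1+\eta)^{2\sigma+2}d(u,v)$.
\end{claim}
\begin{proof}
No edge of $J^\sigma$ is lighter than the distance between its ends, which gives the lower bound. For the upper bound, let $u\neq v$ and take a $4\lambda$-split of a shortest $u$--$v$ path. By Lemma~\ref{lem:stretch}, replace each segment by a path of $G\cup\hat H$ with at most $\beta$ edges and stretch at most $1+\eta$. The result has at most $h$ edges.

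Each replacement has length at most $2\cdot2^\sigma/(4\lambda)=2^{\sigma-1}/\lambda$. So every shortcut $e$ on it has $\est(e)\le2^{\sigma-1}$. Such a shortcut belongs to $J^\sigma$, where its weight is at most $(1+\eta)^{2\sigma}$ times its weight in $\hat H$. Hence $d^{(h)}_{J^\sigma}(u,v)\le(1+\eta)^{2\sigma+1}d(u,v)$, and the oracle loses one more factor of $1+\eta$.
\end{proof}

A shortcut that survives a step stays accurate, since the distance between its ends does not change. A new shortcut $e=\{u,v\}$ of scale $\sigma$ has $d(u,v)\le\est(e)\le2^\sigma$, so it is accurate by Claim~\ref{claim:scale} and induction on $\sigma$. Thus all shortcuts are accurate after the preprocessing and after every step. By Lemma~\ref{lem:stretch}, the links and the weighted shortcuts form a $(1+\eps,\beta)$-hopset. All finite distances are at most $2^L$, so by Claim~\ref{claim:scale} the answers of ${\cal O}_L$ are $(1+\eps)$-approximate.

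By Section~\ref{sec:hier}, line 1 takes $O^*(n)$ time and changes $O^*(1)$ edges. The other lines therefore make $O^*(1)$ oracle updates and queries. The preprocessing builds $L+1$ oracles and makes $O^*(n)$ queries.

\paragraph{Reporting paths.}
We can store with every shortcut a simple path of $G$ between its ends, no longer than its weight. When line 5 weighs $\{u,v\}$, obtain a path of $J^\sigma$ from Lemma~\ref{lem:oracle}. Replace each of its $O^*(1)$ links and shortcuts by the corresponding path of $G$, and remove cycles. This takes $O^*(n^{1+b})$ time. The resulting path has length at most $(1+\eps)d(u,v)\le2d(u,v)$. By the requirement on shortcuts, it stays intact as long as the shortcut is present. A path query is answered in the same way from ${\cal O}_L$.

\medskip
Undoing the weight reduction of Section~\ref{sec:prel}, we have proved our main theorem.

\begin{theorem}\label{thm:main}
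Suppose that layered reachability has a $(p,a,b)$-structure. Let $G$ be a fully dynamic undirected $n$-vertex graph with weights in $[1,W]$, let $1/n\le\eps<1$, and let $2\le\kappa\le\log n$ be an integer. There is a deterministic $(1+\eps)$-approximate distance oracle for $G$ whose preprocessing, worst-case update, and query times are
\[
O^*(n^p+n^2+n^{1+b}),\qquad O^*(n^a+n^b+n),\qquad O^*(n^b)~.
\]
It maintains a $(1+\eps,(\log^\kappa n/\eps)^{O(\kappa)})$-hopset of $G$ with $O^*(n)$ edges and worst-case recourse $O^*(1)$. With $O^*(n^{2+b})$ more preprocessing time and $O^*(n^{1+b})$ more update time, it also reports a $(1+\eps)$-approximate shortest path between any two connected vertices in $O^*(n^{1+b})$ time. All these $O^*$ bounds are to be multiplied by $\log(nW)$.
\end{theorem}

\subsection{Consequences}

We first combine Theorem~\ref{thm:main} with Theorem~\ref{thm:inverse}.

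\begin{theorem}\label{thm:concrete}
Let $G$ be as above, and let $n^{-o(1)}\le\eps<1$. The following can be done deterministically after $n^\omega$ preprocessing time. All bounds are worst-case, and omit a factor of $n^{o(1)}\log(nW)$.
\begin{enumerate}
\item For $a$ as in \eqref{eq:bns}, support updates and $(1+\eps)$-approximate distance queries in $n^a$ time each.
\item For $a,\mu$ as in \eqref{eq:sank}, support updates in $n^a$ time, $(1+\eps)$-approximate distance queries in $n^\mu$ time, and path queries in $n^{1+\mu}$ time.
\item For $a$ as in \eqref{eq:sank} and a fixed set $S\subseteq V$, maintain $(1+\eps)$-approximate distances for all pairs in $S\times V$ in $n^a+|S|\cdot n$ time per update.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\kappa$ so that $O^*(1)=n^{o(1)}$. During preprocessing we can compute each inverse explicitly in $O^*(n^\omega)$ time. At that stage a distance query costs $O^*(1)$ and a path query costs $O^*(n)$, so the whole preprocessing takes $O^*(n^\omega)$ time. The first two items now follow from Theorem~\ref{thm:main}.

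For the third, consider the layered digraphs of ${\cal O}_L$. Let $\pi(f,g)$ be the number of paths from $f$ to $g$, modulo one of the primes. We store $\pi(f,g)$ for all $g$ and all first-layer vertices $f=(s,0)$ with $s\in S$. Inserting or deleting an arc $x\to y$ changes $\pi(f,g)$ by $\pm\pi(f,x)\pi(y,g)$, as in \cite{KS02}. The first factor is stored, and the values of the second take $O^*(n)$ entry queries. So an arc update costs $O^*(n^a+n^{1+\mu}+|S|n)$ time. The stored counts determine each answer of ${\cal O}_L$ on $S\times V$ in $O^*(1)$ time.
\end{proof}

With the bounds of \cite{GU18}, one can take $a<1.407$ in \eqref{eq:bns}, and $a<1.529$ with $\mu<0.529$ in \eqref{eq:sank}; see \cite{BNS19}. Taking $\mu=0.449$ in \eqref{eq:sank}, where $\omega(1,1,\mu)\le2.028$, gives $a<1.58$. These are the entries of Table~\ref{table:main}. With the bounds of \cite{O26,U26}, the exponent in \eqref{eq:bns} drops below $1.31$ \cite[Section 7]{U26}. Those bounds also give $\omega(1,1,1/2)=2$, so $\mu=1/2$ yields $a<1.501$ in \eqref{eq:sank}.

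Finally, the reduction can be reversed. Say that a dynamic problem {\em has exponents $(p,a,b)$} if for every $\delta>0$ it has a deterministic data structure with preprocessing, worst-case update, and query times $n^{p+\delta}$, $n^{a+\delta}$ and $n^{b+\delta}$ on $n$ vertices. We allow extra factors polynomial in the number of layers or in $1/\eps$, whose degree may depend on $\delta$.

\begin{corollary}\label{cor:equiv}
Let $a\ge\max\{1,b\}$ and $p\ge\max\{2,1+b\}$. If one of the following problems has exponents $(p,a,b)$, then all three do.
\begin{enumerate}
\item Layered reachability.
\item $(1+\eps)$-approximate distance queries in undirected graphs with weights in $[1,\poly(n)]$.
\item $(1+\eps)$-approximate distance queries in unweighted undirected graphs.
\end{enumerate}
\end{corollary}
\begin{proof}
The first implies the second by Theorem~\ref{thm:main} with a large constant $\kappa$. (If $\eps<1/n$, Dijkstra's algorithm answers a query in $\poly(1/\eps)$ time.) The third is a special case of the second. To derive the first from the third, ignore the directions in a digraph with layers $0,\dots,h$. A vertex of the first layer reaches a vertex of the last layer exactly when their undirected distance is $h$, and otherwise this distance is at least $h+1$. An estimate with $\eps=1/(h+1)$ tells the two cases apart.
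\end{proof}

\end{document}
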